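# Large deviations of the longest increasing subsequence of random walks: rate functions and exact tail exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytically both tails of the distribution of the length $L_n$ of the longest increasing subsequence of a random walk with $n$ steps. The steps have a bounded symmetric density of compact support, for example the uniform one. We prove that $P(L_n=k)$ decays like $e^{-nJ(k)}$ for fixed $k$, and like $n^{-1/2}e^{-nI(k/n)}$ for $k$ proportional to $n$, where $I$ is analytic and strictly convex. The leading exponents of $J$ and $I$ are exactly $-2$ and $2$. They replace the numerical estimates $-1.6$ and $2.9$ and disprove the conjectured values $-3/2$ and $3$. We also determine the logarithmic asymptotics of both tails, including the constant, in the whole range between the typical values and these two extremes.

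## I. Introduction

The longest increasing subsequence (LIS) of a sequence is a largest selection of its entries that increases from left to right. For a random permutation of $n$ elements its length is close to $2\sqrt n$ [1,2], its fluctuations follow the Tracy–Widom distribution [3], and the rate functions of both tails are known explicitly [1,4,5].

Much less is known for a random walk. For centered steps of finite variance, Angel, Balka and Peres [6] proved that the mean $\mu_n=E L_n$ is $n^{1/2+o(1)}$. Heavy tails can change this exponent [7]. Simulations by Mendonça [8] suggested a logarithmic correction to the mean and a scaling form for the distribution. A recent numerical study treats walks with a drift [9].

The tails were first examined by Börjes, Schawe and Hartmann [10], who sampled walks with uniform steps and $n\le4096$ down to extremely small probabilities. They estimated that the empirical rate function behaves like $L^{-1.6}$ on the left and like $L^{2.9}$ on the right. Mendonça, Schawe and Hartmann [11] then suggested the exact exponents $-3/2$ and $3$. To our knowledge, neither the existence of these rate functions nor their asymptotics has been established in the literature.

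Here we settle both questions. We show that the rate functions exist, and we obtain the asymptotics of the point probabilities in the right tail up to a factor $1+o(1)$. We then prove that, whenever $1\ll m\ll n$,

$$\ln P\Big(L_n\ge \frac nm\,\mu_m\Big)\;\sim\;\ln P(L_n\le\mu_m)\;\sim\;-\frac{\pi}{4}\,\frac nm .$$

The exponents $-2$ and $2$ follow from this law. So does a relation between the two rate functions that contains no free parameter.

The proof of analyticity follows the Ornstein–Zernike method of cutting a path into irreducible pieces, as used for self-avoiding and self-interacting walks [12,13]. What has to be supplied here is the exponential bound on long pieces. For the exponents we compare walks with different step sizes inside one Brownian motion, and we then use block arguments of the kind familiar from small deviations of random walks [14].

Section II defines the model and develops these tools. Section III proves the results and compares them with the numerical findings. Section IV concludes.

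## II. Models and Methods

Let $S_0=0$ and $S_i=X_1+\dots+X_i$, with independent, identically distributed steps. We always assume that the step distribution is *admissible*: it is symmetric, has a bounded density $f$, and is supported in some interval $[-b,b]$. Its variance is $\sigma^2$. The length $L_n$ of the LIS of $S_1,\dots,S_n$ does not change when all steps are multiplied by a positive constant.

The letters $C,c$ denote positive constants that may change from line to line. "With high probability" means with probability tending to one.

We use three elementary facts.

* **(F1)** If time is cut into intervals, their LIS lengths are independent, and $L_n$ lies between the maximum and the sum of these lengths.
* **(F2)** $L_n$ is nondecreasing in every step $X_i$. Appending a step raises it by at most one. Appending a negative step does not raise it, because the previous position could replace the new one.
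* **(F3)** $P(L_n\ge k+l)\le P(L_n\ge k)P(L_n\ge l)$ for positive integers $k,l$. This follows by restarting the walk when its LIS first reaches length $k$, as in Ref. [6].

We also need three published results. The Harris inequality [15] says that an increasing and a decreasing function of independent variables have nonpositive covariance. Next, the LIS length $\ell_M$ of $M$ independent uniform variables satisfies, for every $\eta>0$,

$$P\big(|\ell_M-2\sqrt M|>\eta\sqrt M\big)\le Ce^{-c\sqrt M},\tag{1}$$

see Refs. [1,2,16]. Finally, let $B$ be a standard Brownian motion and let $\mathcal D_t=\max_{r\le s\le t}(B_s-B_r)$ be its largest rise. By Lévy's theorem, $\mathcal D_t$ has the law of $\max_{s\le t}|B_s|$. The classical formulas for this law [17] give, for $r,\lambda>0$,

$$E\mathcal D_1=\sqrt{\pi/2},\qquad P(\mathcal D_1\ge r)\le2e^{-r^2/2},\qquad Ee^{\lambda\mathcal D_t}\le4e^{\lambda^2t/2},\tag{2}$$

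$$\ln P(\mathcal D_t\le r)\sim-\frac{\pi^2t}{8r^2}\qquad(t\to\infty).\tag{3}$$

### A. Cut times in the biased ensemble

In this subsection we scale the steps so that $b=1$, and we fix $\lambda>0$. Put

$$Z_n=Ee^{\lambda L_n},\qquad Q_n=Z_n^{-1}e^{\lambda L_n}P .$$

Thus $Q_n$ is the ensemble sampled in Ref. [10] at the negative temperature $-1/\lambda$. By (F1), the sequence $\ln Z_n$ is subadditive, so

$$\psi=\psi(\lambda)=\lim_{n\to\infty}\frac1n\ln Z_n$$

exists and $Z_n\ge e^{n\psi}$. The records of the walk form an increasing subsequence, so $L_n\ge S_n$. Hence $\psi\ge\ln Ee^{\lambda X_1}>0$.

We first show that the biased walk moves upward.

**Lemma 1.** *There is $c_0>0$ such that, for all large $K$,*

$$E\big[e^{\lambda L_K};\,S_K\le c_0K\big]\le e^{(\psi-c_0)K}.$$

*Proof.* Choose $x\in(0,1)$ with $\lambda x<\psi$, and let $\eta>0$ be small. Paths with $L_K\le xK$ contribute at most $e^{\lambda xK}$.

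Next consider paths having an LIS of length $j+1>xK$ that rises by less than $\eta K$. For a fixed set of $j+1$ times, the successive differences are independent and have densities bounded by $\|f\|_\infty$. The probability that they are all positive with sum below $\eta K$ is therefore at most

$$\frac{(\|f\|_\infty\eta K)^j}{j!}\le\Big(\frac{2e\|f\|_\infty\eta}{x}\Big)^{xK/2}.$$

There are at most $2^K$ sets of times, and the weight is at most $e^{\lambda K}$. For small $\eta$ these paths contribute at most $1$.

In the remaining paths an LIS rises by at least $\eta K$. If $S_K\le\eta K/2$, the walk must lose height $\eta K/2$ outside the time span of this LIS, which takes at least $\eta K/2$ steps. The LIS then fits into a window of $K'=\lceil(1-\eta/2)K\rceil+1$ consecutive times. These paths contribute at most $KZ_{K'}=e^{(1-\eta/2)\psi K+o(K)}$.

All three contributions have exponential rate smaller than $\psi$. ∎

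Call $t\in\{1,\dots,n\}$ a *cut time* of $S_1,\dots,S_n$ if $S_i<S_t$ for $1\le i<t$ and $S_j>S_t$ for $t<j\le n$. At a cut time the LIS length splits exactly into the sum of the lengths for $[1,t]$ and $[t+1,n]$.

**Lemma 2.** *There is $c>0$ such that, for all large $n$,*

$$E\big[e^{\lambda L_n};\text{ none of }1,\dots,n-1\text{ is a cut time}\big]\le e^{(\psi-c)n}.$$

*Proof.* Divide time into $N=\lfloor n/K\rfloor$ blocks of $K$ steps and a remainder. Call a block *slow* if its increment is at most $c_0K$. By (F1) and Lemma 1, any $j$ given blocks are all slow with $Q_n$-probability at most

$$e^{\lambda K}\big(Z_Ke^{-\psi K}\big)^Ne^{-c_0Kj}.$$

Here $Z_Ke^{-\psi K}=e^{o(K)}$, and there are at most $2^N$ sets of blocks. Thus for every $\varepsilon>0$ we can fix $K$ so large that

$$Q_n(\text{more than }\varepsilon N\text{ blocks are slow})\le e^{\lambda K-N}.\tag{4}$$

Choose $\gamma>0$ with $p=P(X_1>\gamma)>0$. Then choose an even integer $r\ge2/\gamma$, an integer $r'\ge2r/c_0$, and $\beta>0$ with $(1-\beta)r\ge\beta(r+r')$. None of these depends on $K$. Fix $K$ so that (4) holds with $\varepsilon=\beta/[10(r+r')]$.

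Group the blocks alternately into *stretches* of $r'$ blocks and *gates* of $r$ blocks, beginning with a stretch. Let $q$ be the number of complete pairs. A stretch is *bad* if it contains a slow block. The incomplete piece at the end also counts as a bad stretch.

A gate is *favourable* if, for every $j$, at most $\beta j$ of the $j$ nearest stretches on its right are bad, and the same holds on its left. This property depends only on the steps outside the gates.

We first count favourable gates. Scanning from left to right, we can cover the right neighbours of all gates that fail the condition on the right by disjoint intervals of stretches, each with a bad fraction above $\beta$. The same works on the other side. So the number of unfavourable gates is at most $2/\beta$ times the number of bad stretches. By (4), for large $n$, at least $q/2$ gates are favourable except on an event of $Q_n$-probability at most $e^{\lambda K-N}$.

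Now follow the walk from the right end of a favourable gate, in units consisting of a stretch and the next gate. A unit with a good stretch gains at least $(c_0r'-r)K\ge rK$, and it never falls more than $K$ below its starting point. A unit with a bad stretch never loses more than $(r+r')K$. By the choice of $\beta$, the walk never falls more than $K$ below the right end of the gate. In the same way, no earlier position lies more than $K$ above its left end.

Call a gate *open* if all its steps exceed $\gamma$. Each half of an open gate rises by more than $K$. Hence the midpoint of an open favourable gate is a cut time.

Condition on the steps outside the gates. By (F2), the weight $e^{\lambda L_n}$ is increasing in the steps inside the gates. The event that no favourable gate is open is decreasing in them. By the Harris inequality, its conditional probability under $Q_n$ is at most its conditional probability under $P$. Consequently

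$$Q_n(\text{no cut time before }n)\le e^{\lambda K-N}+(1-p^{rK})^{q/2}.$$

This decays exponentially in $n$, and $Z_n=e^{n\psi+o(n)}$. ∎

### B. Comparison of walks with different steps

We use the Skorokhod embedding. Put $\tau_0=0$. Let $\tau_{i+1}$ be the first time after $\tau_i$ at which $|B-B_{\tau_i}|$ equals a radius drawn independently with the law of $|X_1|$. Then $S_i=B_{\tau_i}$ is our walk and $E\tau_1=\sigma^2$.

Two walks can be embedded in the same $B$ by using independent radii. The *past* at a stopping time $s$ consists of $B$ up to time $s$ and the radii of the steps begun before $s$. A *visit* to a set $U$ is a time $\tau_i$ with $S_i\in U$. Local times of $B$ are normalized as occupation densities.

The next lemma says that the visits to a narrow cell behave like independent uniform points, and that the Brownian local time counts them.

**Lemma 3.** *Let $0<\eta<1/10$ and let $\delta>0$ be small enough. Let $U=[x_0,x_0+\delta)$, and let $\Lambda$ be the local time of $B$ at $x_0$. Let $v_1<v_2<\dots$ be the visits to $U$ after a finite stopping time $s$, and let $\ell(M)$ be the LIS length of the positions at the first $M$ of them. Conditionally on the past at $s$, the following hold with constants independent of $x_0$, $s$ and that past.*

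*(i) Given the past at $v_j$, the position at $v_{j+1}$ has a density on $U$ between $(1-\eta)/\delta$ and $(1+\eta)/\delta$.*

*(ii) $Ee^{c(\Lambda_{v_1}-\Lambda_s)}\le C$, and*

$$P\big(|\Lambda_{v_M}-\Lambda_s-M\sigma^2/\delta|>2\eta M\sigma^2/\delta\big)\le Ce^{-cM}.$$

*(iii) $P(|\ell(M)-2\sqrt M|>5\eta\sqrt M)\le Ce^{-c\sqrt M}$, and $Ee^{\theta\ell(M)}\le Ce^{8\theta\sqrt M}$ for $0\le\theta\le1/2$.*

*Proof.* (i) Let $f_n$ be the density of $S_n$, and let $\omega_n$ be its oscillation on $[-1,1]$. The characteristic function $\varphi$ of a step is real and square integrable. It satisfies $|\varphi(t)|\le e^{-ct^2}$ for $|t|\le1$ and $\sup_{|t|\ge1}|\varphi(t)|<1$. For $n\ge2$,

$$f_n(u)-f_n(0)=\frac1{2\pi}\int(\cos ut-1)\varphi(t)^n\,dt .$$

Hence $\omega_n=O(n^{-3/2})$ and $\Omega=\sum_{n\ge1}\omega_n<\infty$.

Start the walk at $y\in U$. Let $q_n(z)$ be the density for a first return to $U$ at step $n$ and position $z$. Decomposing at the first return gives

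$$f_n(z-y)=q_n(z)+\sum_{j<n}\int_Uq_j(w)f_{n-j}(z-w)\,dw .$$

Subtract this identity for two points $z,z'\in U$ and sum over $n$. For $\delta\le1$, the return density $\sum_nq_n$ oscillates by at most $2\Omega$ on $U$. It has integral one by recurrence. Thus (i) holds once $2\Omega\delta\le\eta$.

(ii) No local time is gained until $B$ hits $x_0$. At the end of the step then in progress, the walk is within $2b$ of $x_0$. By the local limit theorem for densities, there are $n_0$ and $p_0>0$ such that it is in $U$ after $n_0$ more steps with probability at least $p_0$. The local time gained during these steps has bounded mean, by Tanaka's formula.

So for a large constant $R$, starting from any stopping time, a visit occurs before the local time has grown by $R$ with probability at least $p_0/2$. Iterating gives the exponential moment. The same bound applies conditionally to each $V_j=\Lambda_{v_{j+1}}-\Lambda_{v_j}$.

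Let $w(y)$ be the mean local time at $x_0$ gained during one step from $y$. Translation invariance and the occupation formula give $\int w=E\tau_1=\sigma^2$. Let $T$ be the number of steps until the first return to $U$. Reversing the walk and using recurrence, we obtain

$$\int_UE_y\sum_{0\le i<T}w(S_i)\,dy=\int w=\sigma^2 .$$

Together with (i), this shows that the mean of $V_j$, given the past at $v_{j-1}$, lies between $(1-\eta)\sigma^2/\delta$ and $(1+\eta)\sigma^2/\delta$.

Subtract these conditional means and sum separately over even and odd $j\ge2$. Both sums are martingales whose increments have uniformly bounded conditional exponential moments. The exponential Chebyshev inequality proves (ii).

(iii) Discard the first visit, which changes the length by at most one. By (i), the later positions can be generated by rejection sampling from independent uniform proposals in $U$. Each proposal carries an independent uniform mark and is accepted with conditional probability $1/(1+\eta)$. Proposals with mark below $(1-\eta)/(1+\eta)$ are always accepted, and they form an independent uniform sequence.

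Except on an event of probability $Ce^{-cM}$, our sequence is therefore contained in the first $\lceil(1+2\eta)M\rceil$ proposals, and it contains the first $\lfloor(1-3\eta)M\rfloor$ proposals that are always accepted. Equation (1) gives the first bound.

The second bound follows because (i) gives, for $j\ge8\sqrt M$,

$$P(\ell(M)>j)\le\binom Mj\frac{2^j}{j!}\le\Big(\frac{2e^2M}{j^2}\Big)^j\le e^{-j}.\qquad∎$$

For $h>0$, let $Y_h$ be the LIS length of the positive positions of the walk before it first reaches $[h,\infty)$. This is nondecreasing in $h$. Restarting the walk at successive first passages gives

$$Y_{N(h+b)}\ge Y_h^{(1)}+\dots+Y_h^{(N)},\tag{5}$$

with independent copies of $Y_h$ on the right. The following comparison provides an inequality in the opposite direction.

**Lemma 4.** *Embed two admissible walks $S,S'$ in the same Brownian motion. Let $\kappa=\sigma'/\sigma$ and $\alpha>\kappa$. There is a constant $C$ such that, with high probability as $h\to\infty$,*

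$$Y_h\le\alpha Y'_{h+b}+Ch .$$

*Proof.* Choose $\eta$ so small that $(\alpha/\kappa)(2-5\eta)\sqrt{1-5\eta}>2+7\eta$. Choose $\delta$ so that Lemma 3 applies to both walks.

Fix a cell and a stopping time $s$. Consider the time window from $s$ to the $M$th subsequent visit of $S$ to the cell. Let $\ell$ and $\ell'$ be the LIS lengths of $S$ and $S'$ within this cell and this window.

Apply Lemma 3(ii) to both walks, and note that $(1+2\eta)(1-5\eta)<1-2\eta$. It follows that $S'$ makes at least $\lfloor(1-5\eta)M/\kappa^2\rfloor$ visits in the window, except with probability $Ce^{-cM}$. By Lemma 3(iii), we then have $\ell-\alpha\ell'\le-\eta\sqrt M$ except with probability $Ce^{-c\sqrt M}$.

On the exceptional event, use $\ell'\ge0$, the Cauchy–Schwarz inequality and the moment bound in Lemma 3(iii). For a small fixed $\theta>0$ we obtain

$$E\big[e^{\theta(\ell-\alpha\ell')}\,\big|\,\text{past at }s\big]\le Ce^{-c\sqrt M}\qquad(M\ge0).\tag{6}$$

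Let $C_1$ be the sum of the right side over all $M\ge0$.

Take the cells $U_j=[j\delta,(j+1)\delta)$ for $0\le j<H=\lceil h/\delta\rceil$. A vector of nonnegative integers $(M_0,\dots,M_{H-1})$ defines stopping times as follows. Put $s_0=0$. Let $s_{j+1}$ be the $M_j$th visit of $S$ to $U_j$ after $s_j$, with $s_{j+1}=s_j$ if $M_j=0$. Let $\ell_j,\ell'_j$ be the two LIS lengths in the cell $U_j$ and the window $(s_j,s_{j+1}]$.

Successive conditioning with (6) gives

$$E\sum_{M_0,\dots,M_{H-1}}\exp\Big(\theta\sum_j(\ell_j-\alpha\ell_j')\Big)\le C_1^H .$$

By Markov's inequality, with probability at least $1-e^{-H}$, every vector satisfies

$$\sum_j\ell_j\le\alpha\sum_j\ell_j'+\frac{1+\ln C_1}{\theta}\,H .$$

Take a subsequence realizing $Y_h$. Choose $M_j$ so that $s_{j+1}$ is its last time in $U_j$, with $M_j=0$ if it misses that cell. Then $Y_h\le\sum_j\ell_j$.

The subsequences of $S'$ in the successive cells and windows concatenate to an increasing subsequence. Until $S$ reaches $[h,\infty)$, the Brownian motion stays below $h+b$. Hence $\sum_j\ell_j'\le Y'_{h+b}$. ∎

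### C. Length and height

From now on we normalize $\sigma=1$. Let $y(h)$ be a median of $Y_h$.

**Lemma 5.** *As $h\to\infty$, we have $y(h)/h\to\infty$ and $Y_h/y(h)\to1$ in probability. For every $u>0$ and every other admissible walk of unit variance, with medians $\tilde y(h)$,*

$$y(uh)/\tilde y(h)\to u .$$

*In particular, $y(uh)/y(h)\to u$.*

*Proof. Step 1: superlinear growth.* Put $g=\sup_hEY_h/(h+b)$. By (5) and the law of large numbers, $\liminf Y_h/h\ge g$ almost surely. Suppose that $g<\infty$. Since also $EY_h\le g(h+b)$, we get $Y_h/h\to g$ in probability. We derive a contradiction.

Take $\delta$ as in Lemma 3 and an integer $r>2\delta(g+2)$. Run successive stages $j=1,\dots,\lfloor h/(2\delta)\rfloor$. Stage $j$ lasts until its visits to $[j\delta,(j+1)\delta)$ contain an increasing subsequence of length $r$. By Lemma 3(i) and (ii), the local time at $j\delta$ gained in this stage has conditional mean at most a constant $C$.

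The stage starts below $j\delta$. The process $(B-j\delta)^+$ minus half that local time is a martingale. Optional stopping shows that $B$ reaches $h$ during the stage with conditional probability at most $C/[2(h-j\delta)]\le C/h$.

Thus all stages finish before $B$ reaches $h$ with probability at least $(1-C/h)^{h/(2\delta)}$, which stays bounded away from zero. On this event $Y_h\ge(g+1)h$ for large $h$, a contradiction. Therefore $Y_h/h\to\infty$.

*Step 2: change of scale.* Let $u<\kappa<\alpha'<\alpha$. Apply Lemma 4 at height $uh$ with constant $\alpha'$, taking for $S'$ the other walk multiplied by $\kappa$. For large $h$ we have $Y'_{uh+b}\le Y'_{\kappa h}$, and the latter has the law of $\tilde Y_h$. Step 1 absorbs the error $Ch$. So for any $\alpha>u$ there is a coupling with

$$P\big(Y_{uh}\le\alpha\tilde Y_h\big)\to1.\tag{7}$$

*Step 3: concentration.* Let $W\in[0,\infty]$ be a subsequential limit in distribution of $Y_h/y(h)$. Then $P(W\le1)\ge1/2$ and $P(W\ge1)\ge1/2$.

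Fix $N$. For large $h$, Eq. (5) bounds $Y_h$ from below by $N$ independent copies of $Y_{h/(N+1)}$. By (7), each copy stochastically dominates $Y_h/(N+2)$ up to an error probability tending to zero. Hence $W$ stochastically dominates

$$\frac{W_1+\dots+W_N}{N+2},$$

where the $W_i$ are independent copies of $W$.

Letting $N\to\infty$ gives $W\ge EW$ almost surely. The case $EW=\infty$ is excluded by $P(W\le1)\ge1/2$. So $W$ is constant, and it must equal $1$.

Now (7) gives $\limsup y(uh)/\tilde y(h)\le u$. Exchanging the two walks and replacing $u$ by $1/u$ gives the opposite bound. ∎

We now pass from a fixed height to a fixed time. Let $D_n=\max_{0\le i\le j\le n}(S_j-S_i)$.

**Lemma 6.** *As $n\to\infty$,*

$$\frac{L_n}{y(\sqrt n)}-\frac{D_n}{\sqrt n}\to0\quad\text{in probability}.$$

*For each $\lambda>0$, the expectation $Ee^{\lambda L_n/y(\sqrt n)}$ stays bounded. Consequently*

$$\mu_n\sim\sqrt{\pi/2}\;y(\sqrt n).\tag{8}$$

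*Proof.* Write $h=\sqrt n$.

*Lower bound.* Restart the walk at the finitely many times $\lfloor j\varepsilon n\rfloor<n$, and consider the heights $i\varepsilon h$ with $1\le i\le\varepsilon^{-2}$. By Lemma 5, with high probability each restarted walk satisfies $Y_{i\varepsilon h}\ge(i-1)\varepsilon y(h)$ for all these $i$.

If a restarted walk gains height $i\varepsilon h$ by time $n$, the corresponding subsequence counts towards $L_n$. By Donsker's theorem, the largest such height approximates $D_n$ on the scale $h$, as $n\to\infty$ and then $\varepsilon\to0$. This proves the lower bound.

*Upper bound in one band.* Fix $0<u<v$. Let $L^*$ be the LIS length of those positions among $S_1,\dots,S_{2n}$ that lie in $[uh,vh)$. We claim that, for every $\varepsilon>0$, with high probability

$$L^*\le(v-u+\varepsilon)\,y(h).\tag{9}$$

Let $T$ be the first time from $2n$ on with $S_T\in[vh,vh+b]$. The walk cannot jump over this interval. For large $R$, Kolmogorov's inequality and optional stopping show that it reaches $Rh$ by time $T$ with probability at most $2/R+\sqrt R/(R-v)$.

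If this does not happen, we concatenate three subsequences and get

$$Y_{Rh}\ge Y_{uh}+L^*+Y^{T}_{(R-v)h-b},$$

where $Y^T$ refers to the walk restarted at $T$. Lemma 5 applies to all three $Y$ terms. Since $R-u-(R-v)=v-u$, letting $R\to\infty$ proves (9).

*Upper bound in general.* Fix $R$, and cover $[h,(2R+2)h]$ by finitely many bands of height $\varepsilon h$. Apply (9) to each band with error $\varepsilon^2$. With high probability, every increasing subsequence of $S_1,\dots,S_{2n}$ in this range, with total rise $\Delta$, has length at most $(1+\varepsilon)(\Delta/h+2\varepsilon)y(h)$.

The event $(R+1)h\le S_n\le(R+2)h$ has probability bounded away from zero and is independent of the later steps. On this event, $S_{n+1},\dots,S_{2n}$ lie in the covered range unless they move more than $Rh$ away from $S_n$. The latter has probability at most $R^{-2}$. Since the later steps are a copy of the first $n$ steps,

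$$\limsup_{n\to\infty}P\big(L_n>(1+\varepsilon)(D_n/h+2\varepsilon)\,y(h)\big)\le R^{-2}.$$

Letting $R\to\infty$ proves the upper bound.

*Moments.* We now know that $L_n/y(h)$ converges in distribution to $\mathcal D_1$. By (2) and (F3), for every fixed $r$ and all large $n$,

$$P\big(L_n\ge j\lceil r\,y(h)\rceil\big)\le\big(3e^{-r^2/2}\big)^j\qquad(j\ge1).$$

Taking $r$ large in terms of $\lambda$ bounds the exponential moment. Uniform integrability and (2) give (8). ∎

By Lemma 5 and Eq. (8), the function

$$s_n=\mu_n/\sqrt n\tag{10}$$

is slowly varying and tends to infinity. It is asymptotically the same for all admissible step distributions.

## III. Results

### A. Existence and shape of the rate functions

**Theorem 1.** *Let the step distribution be admissible.*

*(a) There are positive real-analytic functions $I$ and $A$ on $(0,1)$ such that*

$$P(L_n=k)=(1+o(1))\,\frac{A(k/n)}{\sqrt n}\,e^{-nI(k/n)},\tag{11}$$

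*uniformly for $k/n$ in compact subsets of $(0,1)$. Moreover $I'>0$, $I''>0$, $I(0+)=0$, $I(1-)=\ln2$ and $I'(1-)=\infty$. For $0<x<1$,*

$$-\frac1n\ln P(L_n\ge xn)\to I(x).$$

*(b) For every integer $k\ge1$, the limits*

$$J(k)=-\lim_{n\to\infty}\frac1n\ln P(L_n=k)=-\lim_{n\to\infty}\frac1n\ln P(L_n\le k)$$

*exist, coincide, and lie in $(0,\ln2]$.*

*Proof.* (a) Let $G(z,u)=\sum_{n\ge1}z^nEu^{L_n}$. Define four series by restricting the expectation in this sum:

* $F_0$ to paths without a cut time;
* $F_1$ to paths whose only cut time is $n$;
* $F$ to paths with all $S_i>0$ whose only cut time is $n$;
* $F_2$ to paths with all $S_i>0$ and no cut time, with a constant term $1$ added for the empty path.

Cut a path at all its cut times. The pieces use disjoint sets of steps and their LIS lengths add, so

$$G=F_0+\frac{F_1F_2}{1-F}.\tag{12}$$

Fix $\lambda>0$ and put $z_\lambda=e^{-\psi(\lambda)}$. By Lemma 2 and $L_n\le n$, all four series converge in a polydisc whose radii exceed $z_\lambda$ and $e^\lambda$.

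The radius of convergence of $G(\cdot,e^\lambda)$ is $z_\lambda$. All coefficients are nonnegative, so (12) forces

$$F(z_\lambda,e^\lambda)=1.\tag{13}$$

Indeed, a smaller value would let $G$ converge beyond $z_\lambda$, and a larger value would make it diverge before $z_\lambda$. Since $\partial_zF>0$, the implicit function theorem shows that $\psi$ is analytic on $(0,\infty)$.

Write $F=\sum F_{n,k}z^nu^k$. By (13), the numbers $F_{n,k}z_\lambda^ne^{\lambda k}$ are the probabilities of a random pair $(\nu,\xi)$. Differentiating (13) twice gives

$$\psi'=\frac{E\xi}{E\nu},\qquad\psi''=\frac{E(\xi-\psi'\nu)^2}{E\nu}.$$

A single positive step gives $F_{1,1}>0$. The event $0<S_2<S_1<S_3$ has probability $1/24$ and gives $F_{3,2}>0$. The pairs $(1,1)$ and $(3,2)$ are not proportional, so $\psi''>0$.

These two pairs also generate $\mathbb Z^2$. By the equality case of the triangle inequality, the only solution of $F(z,e^{\lambda+it})=1$ with $|z|\le z_\lambda$ and $|t|\le\pi$ is therefore $z=z_\lambda$, $t=0$.

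Compactness and Cauchy's formula applied to (12) now give $t_0,c>0$ such that

$$Ee^{(\lambda+it)L_n}=\mathbf 1_{\{|t|\le t_0\}}\,R(\lambda+it)\,e^{n\psi(\lambda+it)}+O\big(e^{n(\psi(\lambda)-c)}\big)\tag{14}$$

for $|t|\le\pi$, locally uniformly in $\lambda$. Here $R=F_1F_2/(z\,\partial_zF)$, evaluated at the simple root. It is analytic, and it is positive for real arguments.

We next find the range of $\psi'$. Since $\psi\le m^{-1}\ln Z_m$, we have $0\le\psi'(0+)\le\mu_m/m$ for every $m$. Hence $\psi'(0+)=0$. Considering paths with only positive steps, and using (F2), we get

$$\lambda-\ln2\le\psi(\lambda)\le\ln\frac{1+e^\lambda}{2}.\tag{15}$$

So $\psi'(\infty)=1$. Each $x\in(0,1)$ therefore determines a unique $\lambda$ with $\psi'(\lambda)=x$, and we put

$$I(x)=\lambda x-\psi(\lambda)=\sup_{\lambda'>0}\,[\lambda'x-\psi(\lambda')].$$

Then $I'=\lambda$ and $I''=1/\psi''$. The boundary values follow from $0<I(x)\le\lambda x$ and (15).

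Finally, take $x=k/n$ and insert (14) into

$$P(L_n=k)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-(\lambda+it)k}\,Ee^{(\lambda+it)L_n}\,dt .$$

The linear term in $t$ cancels in the exponent. For small $t_0$, Laplace's method gives (11) with $A(x)=R(\lambda)/\sqrt{2\pi\psi''(\lambda)}$. This last step is the standard local limit argument for generating functions [18]. The statement about $P(L_n\ge xn)$ follows from (11) and the bound $P(L_n\ge xn)\le Z_ne^{-\lambda xn}$.

(b) By (F1), $P(L_n\le k)$ is submultiplicative in $n$, so its exponential rate exists. The rate is positive because $P(L_{k+1}\le k)<1$. It is at most $\ln2$ because a decreasing path has $L_n=1$.

Suppose that $L_{n-k}\le k$. Prescribe the signs of the last $k$ steps to be positive while the LIS length is below $k$, and negative afterwards. By (F2), this produces $L_n=k$. Thus

$$P(L_n=k)\ge2^{-k}P(L_{n-k}\le k),$$

and the two rates agree. ∎

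### B. Leading order behavior of both tails

**Theorem 2.** *Let the step distribution be admissible. Let $m=m(n)$ be integers with $m\to\infty$ and $n/m\to\infty$. Then*

$$\ln P(L_n\ge k)\sim-\frac{\pi n}{4m}\qquad\text{if }k\sim\frac nm\,\mu_m,\tag{16}$$

$$\ln P(L_n\le k)\sim-\frac{\pi n}{4m}\qquad\text{if }k\sim\mu_m.\tag{17}$$

Since $\mu_m$ is regularly varying with index $1/2$, Eq. (16) covers every sequence with $\mu_n\ll k\ll n$. Likewise, Eq. (17) covers every sequence with $1\ll k\ll\mu_n$.

*Proof.* Write $a=\sqrt{\pi/2}$ and $y=y(\sqrt m)$, so that $\mu_m\sim ay$. Fix an integer $t\ge1$ and $0<\varepsilon<1/2$. Lemmas 5 and 6 and Donsker's theorem give the convergence in distribution

$$\Big(\frac{L_{tm}}y,\frac{D_{tm}}{\sqrt m},\frac{S_{tm}}{\sqrt m}\Big)\Rightarrow(\mathcal D_t,\mathcal D_t,B_t).\tag{18}$$

The exponential moments of the first coordinate converge as well. In each of the four bounds below we first let $n\to\infty$, then $t\to\infty$, and then $\varepsilon\to0$.

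*Right tail, upper bound.* By (F1) and Markov's inequality,

$$P(L_n\ge k)\le e^{-ak/y}\big(Ee^{aL_{tm}/y}\big)^{\lceil n/(tm)\rceil}.$$

Here $ak/y\sim a^2n/m$. Using (2), we find

$$\limsup\frac mn\ln P(L_n\ge k)\le-a^2+\frac{a^2}2+\frac{\ln4}t=-\frac\pi4+\frac{\ln4}t .$$

*Right tail, lower bound.* Put $h=(1+2\varepsilon)at\sqrt m$. Call a block of $tm$ steps successful if its increment is at least $h$ and the walk started at its beginning has $Y_h\ge(1+\varepsilon)aty$. By Lemma 5, the probability of success tends to $P(B_t\ge(1+2\varepsilon)at)$.

In a successful block, the values of the subsequence counted by $Y_h$ lie between the initial and final positions of the block. These subsequences therefore concatenate. If the first $\lfloor n/(tm)\rfloor$ blocks all succeed, then $L_n\ge k$ for large $n$. Thus

$$\liminf\frac mn\ln P(L_n\ge k)\ge\frac1t\ln P\big(B_t\ge(1+2\varepsilon)at\big).$$

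As $t\to\infty$, the right side tends to $-(1+2\varepsilon)^2\pi/4$. This proves (16).

*Left tail, upper bound.* By (F1),

$$P(L_n\le k)\le P(L_{tm}\le k)^{\lfloor n/(tm)\rfloor}.$$

By (18), $P(L_{tm}\le k)\to P(\mathcal D_t\le a)$. By (3), $t^{-1}\ln P(\mathcal D_t\le a)$ tends to $-\pi^2/(8a^2)=-\pi/4$.

*Left tail, lower bound.* Divide time alternately into short segments of $m$ steps and long segments of $tm$ steps. We require that:

* the largest rise in every segment is at most $2\sqrt m$;
* every long segment has LIS length at most $(1-2\varepsilon)k$;
* every short segment has LIS length at most $\varepsilon k$ and increment at most $-9\sqrt m$.

By (18) and $a<2$, a long segment meets its conditions with limiting probability $P(\mathcal D_t\le(1-2\varepsilon)a)$. For a short segment the limit is

$$p_\varepsilon=P(\mathcal D_1\le\varepsilon a,\ B_1\le-9).$$

This is positive, since $B$ stays uniformly close to a steep descending line with positive probability.

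Suppose that $q\ge1$ complete short segments lie between two times. At most $q+3$ other segments or parts of segments lie between them. So the walk changes by at most

$$\big(2(q+3)-9q\big)\sqrt m<0 .$$

An increasing subsequence is thus confined to one long segment and its two short neighbours, and its length is at most $k$. Since the segments are independent,

$$\liminf\frac mn\ln P(L_n\le k)\ge\frac{\ln P\big(\mathcal D_t\le(1-2\varepsilon)a\big)+\ln p_\varepsilon}{t+1}.$$

By (3), the right side tends to $-\pi/[4(1-2\varepsilon)^2]$. This proves (17). ∎

**Corollary 3.** *As $m\to\infty$,*

$$I(\mu_m/m)\sim J(\lfloor\mu_m\rfloor)\sim\frac{\pi}{4m}.\tag{19}$$

*The function $I$ is regularly varying at $0$ with index $2$, and $J$ is regularly varying at infinity with index $-2$. In particular,*

$$I(x)=x^{2+o(1)}\quad(x\to0),\qquad J(k)=k^{-2+o(1)}\quad(k\to\infty).$$

*Neither is a pure power: $I(x)/x^2\to0$ and $k^2J(k)\to\infty$. In these limits, $I$ and $J$ are asymptotically the same for all admissible step distributions, and*

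$$I\Big(\frac4\pi\,kJ(k)\Big)\sim J(k)\qquad(k\to\infty).\tag{20}$$

*Proof.* For each $m$, choose $n\ge m^2$ so large that the two finite-$n$ rates in Theorem 1, at $x=\mu_m/m$ and $k=\lfloor\mu_m\rfloor$, are within $m^{-2}$ of their limits. Theorem 2 then gives (19).

The functions $I$ and $J$ are monotone, and $\mu_m/m$ and $\mu_m$ are regularly varying with indices $-1/2$ and $1/2$. Asymptotic inversion gives the indices $2$ and $-2$. At the arguments in (19),

$$\frac{I(x)}{x^2}\sim\frac{\pi}{4s_m^2},\qquad k^2J(k)\sim\frac{\pi s_m^2}{4}.$$

The claims about pure powers and universality now follow from the properties of $s_m$ stated after (10). For (20), choose $m$ with $\mu_m\sim k$. Then $4kJ(k)/\pi\sim\mu_m/m$, and (19) applies. ∎

### C. Comparison with the numerical results

The empirical rate function $-n^{-1}\ln P(L_n=k)$ of Ref. [10] converges to $J(k)$ for fixed $k$, and to $I(x)$ for $k/n\to x\in(0,1)$. Corollary 3 shows that its leading exponents are $-2$ and $2$. This excludes both the fitted values of Ref. [10] and the conjecture of Ref. [11].

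A fit can nevertheless return a larger exponent on the right. The local slope $xI'(x)/I(x)$ is continuous. It tends to $2$ as $x\to0$, by regular variation and convexity, and to infinity as $x\to1$, by Theorem 1. It therefore takes every value above $2$, including $2.9$. In particular, the upward bend of the far right tail persists in the limit $n\to\infty$. On the left, the diverging factor $k^2J(k)$ makes the decay slower than $k^{-2}$, which agrees in direction with the fitted exponent $-1.6$.

Theorem 2 also shows how far the data collapse in the variable $k/\mu_n$ extends. By Lemma 6, $L_n/\mu_n$ converges in distribution to $\sqrt{2/\pi}\,\mathcal D_1$. Extrapolating this limit into the tails would give the logarithmic probabilities $-\frac\pi4(k/\mu_n)^2$ on the right and $-\frac\pi4(\mu_n/k)^2$ on the left. With $m$ as in Theorem 2, the true values are

$$\ln P(L_n\ge k)\sim-\frac\pi4\Big(\frac{k}{\mu_n}\Big)^2\Big(\frac{s_n}{s_m}\Big)^2,\qquad
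\ln P(L_n\le k)\sim-\frac\pi4\Big(\frac{\mu_n}{k}\Big)^2\Big(\frac{s_m}{s_n}\Big)^2 .$$

On the logarithmic scale, the collapse thus holds exactly when $s_m\sim s_n$. For $k$ proportional to $n$, and for fixed $k$, it fails by a factor of order $s_n^2$, which diverges.

## IV. Conclusions

For random walks with admissible steps, including the uniform steps of Ref. [10], we proved that both rate functions of the LIS length exist. The right one is analytic and strictly convex, so there is no phase transition inside the right tail, and the point probabilities there obey Eq. (11). The leading exponents are $-2$ and $2$. Between the typical values and the two extremes, both tails follow the same law with the constant $\pi/4$.

Our formulas express the slowly varying corrections through the mean, and we have not determined the growth of $s_n$ itself. Any asymptotic formula for the mean transfers directly to both tails. For example, if $s_n\sim s_*(\ln n)^\beta$, then Eq. (19) gives

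$$I(x)\sim\frac{\pi x^2}{4s_*^2\,[2\ln(1/x)]^{2\beta}},\qquad J(k)\sim\frac{\pi s_*^2\,(2\ln k)^{2\beta}}{4k^2}.$$

Equation (20) needs no such input and could be tested with the sampling method of Ref. [10]. A natural next step is to treat unbounded steps, where Lemmas 1–4 would have to control the effect of long jumps.
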